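# Sharp gradient bounds and Riesz potential estimates for strongly singular or degenerate parabolic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study parabolic systems $u_t-\operatorname{div}A(x,t,Du)=f$ whose diffusion is radial and $p$-elliptic only for large gradients, Dini continuous in $x$ and measurable in $t$. For every $p>1$ we prove that $Du$ is locally bounded if $f$ belongs to the Lorentz space $L^{n+2,1}$. No further assumption on the weak solution is needed for $p\ge\frac{2n}{n+2}$; below this value we require $u\in L^{n(2-p)/p}_{loc}$. Both integrability conditions are optimal. The result follows from a pointwise potential estimate. If $A$ is of class $C^{1,1}$ for large gradients, this estimate bounds $|Du|$ in terms of the caloric Riesz potential of $|f|$ for $p>\frac{2n}{n+1}$, and we show that this range is exact. This covers the parabolic $p$-Laplace system.

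## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be bounded and open, with $n\ge2$, and let $N\ge1$. We consider weak solutions $u:\Omega_T\to\mathbb R^N$ of

$$\partial_tu-\operatorname{div}A(x,t,Du)=f\qquad\text{in }\Omega_T=\Omega\times(0,T).\tag{1.1}$$

The two model fields are

$$A(\xi)=(|\xi|-1)_+^{p-1}\frac{\xi}{|\xi|}\qquad\text{and}\qquad A(\xi)=|\xi|^{p-2}\xi,\qquad p>1.\tag{1.2}$$

The first carries no information where $|Du|\le 1$, so boundedness is the strongest regularity one can expect of the full gradient. Our aim is to determine exactly which assumptions on $f$ and $u$ guarantee it.

We first recall what is known. Lipschitz bounds for strongly degenerate elliptic problems are due to L. Brasco [5] and to A. Clop, R. Giova, F. Hatami and A. Passarelli di Napoli [8]. The parabolic case was treated by P. Ambrosio and F. Bäuerlein [1], for coefficients that are Lipschitz in $x$. They obtain $Du\in L^\infty_{loc}$ in two cases:

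- $p>\frac{2n}{n+2}$ and $f\in L^{\hat n+2}\log^\alpha L$ with $\alpha>2\hat n+3$, where $\hat n=n$ for $n\geq3$ and $\hat n>2$ for $n=2$;
- $p\le\frac{2n}{n+2}$, $f=0$ and $u$ bounded.

Continuity results for strongly degenerate evolutions, under supercritical Lebesgue conditions on $f$, appear in [4, 20] and, for the $(1,p)$-Laplace system, in [21]. For systems of $p$-Laplace type with $p>\frac{2n}{n+2}$, T. Kuusi and G. Mingione [13, 16] reached the borderline condition $f\in L^{n+2,1}$; see also [2] for asymptotically regular systems.

Pointwise gradient bounds by Riesz potentials are known for parabolic *equations*. They were proved by Kuusi and Mingione [14, 15] for $p>2-\frac1{n+1}$, and by H. Dong and H. Zhu [10] for $p>\frac{2n}{n+1}$. They are also known for *elliptic* systems [17, 7]. We are not aware of such a bound for the parabolic $p$-Laplace system.

Throughout the paper we write

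$$\kappa_m:=n(p-2)+mp,\qquad m_0:=\frac{n(2-p)}{p},$$

so that $\kappa_m>0$ if and only if $m>m_0$. Conditions (A1)–(A4) are stated in Subsection 1.1, and the notation is explained in Section 2.

**Theorem 1.1.** *Let $p>1$, assume (A1)–(A3), and let $u$ be a weak solution of (1.1) with $f\in L^{n+2,1}_{loc}(\Omega_T,\mathbb R^N)$. If $p<\frac{2n}{n+2}$, assume also that $u\in L^{m_0}_{loc}(\Omega_T,\mathbb R^N)$. Then $Du$ is locally bounded. Moreover, for $Q_{2R}=Q_{2R}(z_0)\Subset\Omega_T$ with $R\le R_0$,*

$$\operatorname*{ess\,sup}_{Q_R}|Du|\le c\,\sigma+c\,\|f\|_{L^{n+2,1}(Q_{2R})}^{\frac{n+2}{p(n+1)-n}}+c\,\mathbf U,\tag{1.3}$$

*where $\mathbf U$ is given as follows.*

*(a) If $p>\frac{2n}{n+2}$, then $\mathbf U=\big[⨍_{Q_{2R}}(1+|Du|)^p\,dz\big]^{1/\kappa}$ with $\kappa=\min\{2,\kappa_2/2\}$.*

*(b) If $p\le\frac{2n}{n+2}$, then $u$ is locally bounded and, for any $m\in(m_0,n+2)$, we may take $\mathbf U=\big[1+\inf_{\mathsf k\in\mathbb R^N}⨍_{Q_{2R}}|u-\mathsf k|^mR^{-m}\,dz\big]^{2/\kappa_m}$.*

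*The constant $c$ depends on $n,N,p,L$ and, in (b), on $m$. The radius $R_0>0$ depends also on $\omega$.*

Since $L^{n+2}\log^\alpha L\subset L^{n+2,1}$ for $\alpha>n+1$, this contains the boundedness statements of [1]. It removes the loss in dimension two, admits a datum in the subcritical range, and replaces the exponential dependence on $f$ by a power.

The endpoint $u\in L^{m_0}$ requires a separate argument. Local boundedness of $u$ for subcritical systems is proved in [3] under $u\in L^m$ with $m>m_0$. According to [3, Remark 1.3], the endpoint $p=\frac{2n}{n+2}$, $m_0=2$ was known for the scalar model equation but not for systems.

Theorem 1.1 rests on a pointwise estimate. For $\lambda>0$ set

$$Q^\lambda_\rho(z_0):=B_\rho(x_0)\times(t_0-\lambda^{2-p}\rho^2,t_0),\qquad \mathbf F^\lambda_s(\rho):=\rho\Big(⨍_{Q^\lambda_\rho(z_0)}|f|^s\,dz\Big)^{1/s}.$$

Fix $d\in\{1,2\}$ and $m\ge d$ with $\kappa_m>0$, taking $m=d$ if $p\ge2$. Define

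$$q:=\begin{cases}m&\text{if }p<2,\\ p&\text{if }p\ge2,\ d=2,\\ p-1+\frac1n&\text{if }p\ge 2,\ d=1.\end{cases}\tag{1.4}$$

**Theorem 1.2.** *Let $p>1$ and assume (A1)–(A3). If $d=1$, assume also (A4). For every $S\ge1$ there are $c=c(n,N,p,L,m,S)$ and $R_0>0$, the latter depending also on $\omega$, with the following property. Let $u$ be a weak solution of (1.1), let $z_0$ be a Lebesgue point of $Du$, and let $Q^\lambda_r(z_0)\Subset\Omega_T$ with $r\le R_0$ and $\lambda\ge c\sigma$. If*

$$\inf_{\mathsf k\in\mathbb R^N}\Big(⨍_{Q^\lambda_{r/2}(z_0)}|u-\mathsf k|^q\,dz\Big)^{1/q}\le S\lambda r\tag{1.5}$$

*and*

$$\int_0^r\mathbf F_d^\lambda(\rho)\,\frac{d\rho}{\rho}+\sup_{\rho\le r/2}\mathbf F^\lambda_m(\rho)\le\frac{\lambda^{p-1}}{c},\tag{1.6}$$

*then $|Du(z_0)|\le c\lambda$.*

When $m=d$, the supremum in (1.6) is controlled by the integral and can be omitted. For $d=1$ the integral is the intrinsic version of the caloric Riesz potential

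$$\mathbf I_1^{|f|}(z_0,R):=\int_0^R\rho^{-(n+1)}\int_{Q_\rho(z_0)}|f|\,dz\,\frac{d\rho}{\rho}.$$

**Corollary 1.3.** *Let $p>\frac{2n}{n+1}$, assume (A1)–(A4), and let $u$ be a weak solution of (1.1) with $f\in L^1_{loc}$. Let $z_0$ be a Lebesgue point of $Du$ with $Q_{2R}(z_0)\Subset\Omega_T$ and $R\le R_0$. If $p\ge2$, then*

$$|Du(z_0)|\le c\,\sigma+c\,\mathbf I^{|f|}_1(z_0,2R)+c⨍_{Q_R(z_0)}(1+|Du|)^{p-1}dz.$$

*If $p<2$, then*

$$|Du(z_0)|\le c\,\sigma+c\Big[1+\mathbf I^{|f|}_1(z_0,2R)+\inf_{\mathsf k}⨍_{Q_R(z_0)}\frac{|u-\mathsf k|}{R}\,dz\Big]^{\frac{2}{p(n+1)-2n}}.$$

*Here $c=c(n,N,p,L)$, and $R_0$ depends also on $\omega$.*

The hypotheses on $f$, $u$ and $p$ cannot be weakened, even for $N=1$. We write $f^*$ for the decreasing rearrangement of $|f|$.

**Theorem 1.4.** *(a) Let $p>1$, let $A$ be either field in (1.2), and let $\psi\geq 0$ be non-increasing with $\int_0^1y^{\frac1{n+2}}\psi(y)\frac{dy}y=\infty$. Then there is a bounded weak solution with $f^*\le\psi$ a.e. whose gradient is not locally bounded.*

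*(b) For $p<\frac{2n}{n+2}$, the condition $u\in L^{m_0}_{loc}$ in Theorem 1.1 cannot be replaced by $u\in L^{m_0,\infty}_{loc}$.*

*(c) For $1<p\le\frac{2n}{n+1}$ and the $p$-Laplacian, $|Du(z_0)|$ cannot be bounded in terms of $\|u\|_{L^\infty}$ and $\mathbf I_1^{|f|}(z_0,R)$, for any fixed $R$.*

In particular, neither $L^{n+2,s}$ with $s>1$ nor $L^{n+2}\log^{n+1}L$ can replace $L^{n+2,1}$. Part (b) is a known example, included for completeness. We leave open whether (A4) can be removed from the case $d=1$. It plays no role in Theorem 1.1.

### 1.1. Structural conditions on the vector field $A$

The map $A:\Omega_T\times\mathbb R^{Nn}\to\mathbb R^{Nn}$ is a Carathéodory function. We assume that there are $\sigma>0$, $L\ge1$ and a measurable function $a(x,t,s)$, locally Lipschitz in $s\in[\sigma,\infty)$, such that the following hold for all $x,y\in\Omega$, a.e. $t$ and $s\ge\sigma$.

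- **(A1)** $A(x,t,\xi)=a(x,t,|\xi|)\,\xi$ for $|\xi|\ge\sigma$, and $|A(x,t,\xi)|\le L\sigma^{p-1}$ for $|\xi|<\sigma$.
- **(A2)** Both $a$ and $\partial_s(sa)$ lie between $L^{-1}s^{p-2}$ and $Ls^{p-2}$.
- **(A3)** $|a(x,t,s)-a(y,t,s)|\le\omega(|x-y|)s^{p-2}$, with $\omega$ non-decreasing and $\int_0^1\omega(\rho)\frac{d\rho}\rho<\infty$.

For the Riesz potential estimate we also use:

- **(A4)** $\partial_sa$ is locally Lipschitz in $s$, and $|\partial_{ss}a|\le Ls^{p-4}$.

Neither monotonicity nor radial structure is required for $|\xi|<\sigma$. The fields of [1] satisfy (A1)–(A3) with $\sigma=2$ and linear $\omega$, after modification on a null set. The fields in (1.2) satisfy (A1)–(A4), the first with $\sigma=2$ and the second with any $\sigma>0$.

### 1.2. Strategy of the proof

We never differentiate (1.1). The key step is to show that $u$ agrees with a bounded truncation up to an error that is *linear* in $\int|f|^d$. This uses a De Giorgi iteration for $|u|$, which the radial structure allows. The truncation can then be compared with other solutions by ordinary energy estimates, even when $f$ is only integrable. This substitutes for the scalar comparison estimates of [10, 14, 15], which are not available for systems.

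The comparison shows that $u$ is close to an affine map at some smaller scale. If the slope of that map is small, we restart. Otherwise the system is non-degenerate at that slope, and the approximation improves geometrically with summable errors.

Several ingredients are classical. The subsolution property of $|Dv|^2$, intrinsic scaling, and the distinction between degenerate and non-degenerate regimes come from the theory of Uhlenbeck and DiBenedetto–Friedman; see [9]. Approximation by affine maps follows Caffarelli [6]. The restart is a form of the exit time argument of [14, 15, 16], and vectorial truncations are central in [17].

### 1.3. Plan of the paper

Section 2 collects notation and linear theory. Section 3 contains the truncation argument and the endpoint $u\in L^{m_0}$. Section 4 treats the systems with frozen coefficients. Theorem 1.2 is proved in Section 5, Theorem 1.1 and Corollary 1.3 in Section 6, and Theorem 1.4 in Section 7.

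## 2. Preliminaries

### 2.1. Notation and essential tools

We write $z=(x,t)$ and $Q_\rho(z_0)=Q^1_\rho(z_0)$, and we omit the vertex when it is the origin. Mean values are denoted by $⨍$, and $\|f\|_{L^{n+2,1}}=\int_0^\infty y^{\frac1{n+2}}f^*(y)\frac{dy}y$. Lebesgue points refer to the cylinders $Q_\rho(z_0)$; almost every point is one. Affine maps $\ell$ depend on $x$ only. We use the scale invariant norms

$$\|w\|_{s,\rho}:=\frac1\rho\Big(⨍_{Q_\rho}|w|^s\,dz\Big)^{1/s}.$$

A *weak solution* is a map $u\in C^0((0,T);L^2(\Omega,\mathbb R^N))\cap L^p(0,T;W^{1,p}(\Omega,\mathbb R^N))$ that satisfies (1.1) in the sense of distributions. Tests with functions of $u$ are justified by mollifying in $x$.

The map

$$\tilde u(x,t)=\frac{u(x_0+rx,\,t_0+\lambda^{2-p}r^2t)}{\lambda r}\tag{2.1}$$

solves a system of the same type, with the same $L$. The quantities $\sigma$, $\omega(\rho)$ and $\mathbf F^\lambda_s(r\rho)$ become $\sigma/\lambda$, $\omega(r\rho)$ and $\lambda^{1-p}\mathbf F^\lambda_s(r\rho)$.

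In Sections 2–5, $u$ is therefore a weak solution near $\overline{Q_1}$ and $\sigma\le\frac18$. We write $\mathbf F_s(\rho)=\mathbf F^1_s(\rho)$, $\mathbf F_s=\mathbf F_s(1)$ and $\omega_1=\omega(1)$. Constants $c$ may depend on $n,N,p,L,m$ and on the bounds ($S$, $\Lambda$, and so on) fixed in each statement. They do not depend on $\sigma$. Further dependencies are shown by subscripts.

We use the parabolic Sobolev inequality [9, Ch. I, §3]. For $\frac12\le r\le1$ and $s\ge1$,

$$\int_{B_r\times I}|w|^{p(1+\frac sn)}dz\le c\int_{B_r\times I}(|Dw|^p+|w|^p)\,dz\ \Big(\sup_I\int_{B_r}|w|^sdx\Big)^{p/n}.\tag{2.2}$$

**Lemma 2.1.** *Given $C>1$ and $\beta>0$, there is $y_*>0$ with the following property. If $\Phi,Y_j\ge0$, $Y_0\le y_*$ and $Y_{j+1}\le C^{j+1}(Y_j+\Phi)^{1+\beta}$ for all $j$, then $\inf_jY_j\le\Phi$.*

*Proof.* Let $b=C^{1/\beta}$ and define $y_*$ by $2^{1+\beta}Cy_*^\beta=1/b$. If $Y_j$ and $\Phi$ are both at most $y_*b^{-j}$, then $Y_{j+1}\le y_*b^{-j-1}$. If $\Phi=0$, this gives $Y_j\to0$. Otherwise $Y_j<\Phi$ at the first $j$ with $\Phi>y_*b^{-j}$. ∎

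### 2.2. Uniformly parabolic problems

We use three standard facts. Their constants depend only on the dimensions and the ellipticity bounds.

**(L1)** [18, Ch. VI] Consider a scalar equation $\partial_tw=\operatorname{div}(\mathbb BDw)$ in $Q_1$ with bounded, measurable, uniformly elliptic $\mathbb B$.

- Non-negative subsolutions satisfy $\sup_{Q_{1/2}}w\le c\|w\|_{L^2(Q_{3/4})}$.
- Solutions satisfy $\operatorname{osc}_{Q_\rho}w\le c\rho^\alpha\|w\|_{L^2(Q_1)}$ for $\rho\le\frac12$ and some $\alpha\in(0,1)$.
- Non-negative supersolutions satisfy $\int_{B_{1/2}\times(-1/4,-2\vartheta^2)}w\le c_\vartheta\inf_{Q_\vartheta}w$ for $\vartheta\le\frac14$.

**(L2)** [11] Let $\partial_tw=\operatorname{div}\mathsf G$ in $Q_1$, with $Dw\in L^2$, $\langle\mathsf G,Dw\rangle\ge|Dw|^2/c_0$ and $|\mathsf G|\le c_0|Dw|$. Then $\|Dw\|_{L^{2+2\alpha}(Q_{1/2})}\le c\|w\|_{L^2(Q_1)}$ for some $\alpha\in(0,1)$.

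**(L3)** If a field $\mathsf A(t,\xi)$ is uniformly Lipschitz and strongly monotone in $\xi$, its Cauchy–Dirichlet problem is solvable [19, Ch. 2]. By difference quotients, its solutions have second spatial derivatives in $L^2_{loc}$.

**Lemma 2.2.** *Let $\hat e\in\mathbb R^{Nn}$ be a unit vector, and let $\mathcal A(t)\xi=\mathsf a(t)\xi+\mathsf b(t)\langle\hat e,\xi\rangle\hat e$ with $\mathsf a,\ \mathsf a+\mathsf b\in[c_0^{-1},c_0]$. Let $\rho\le1$ and $\nu=1+\frac1{n+2}$.*

*(i) For $g,G\in L^1(Q_\rho)$ there is a distributional solution $\mathsf z$ of $\partial_t\mathsf z-\operatorname{div}(\mathcal AD\mathsf z)=g+\operatorname{div}G$ in $Q_\rho$ with $\|\mathsf z\|_{L^\nu}\le c(\|g\|_{L^1}+\|G\|_{L^1})$.*

*(ii) Every $L^1$ solution $h$ of the homogeneous system in $Q_\rho$ satisfies $\sup_{Q_{\rho/2}}|h|\le c\rho\|h\|_{1,\rho}$ and, for $\vartheta\le\frac12$,*

$$\inf_\ell\|h-\ell\|_{2,\vartheta\rho}\le c\vartheta\inf_\ell\|h-\ell\|_{1,\rho}.$$

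*Proof.* The Fourier symbols at different times commute. So the fundamental matrix from time $s$ to time $t$ is that of the constant coefficient system obtained by averaging $\mathcal A$ over $(s,t)$. This matrix and its $x$-derivatives obey uniform Gaussian bounds.

Assertion (i) follows from Duhamel's formula and Minkowski's inequality, because $\nu<\frac{n+2}{n+1}$. Representing a cut-off multiple of $h$ in the same way gives interior bounds for $h$, $Dh$ and $D^2h$ in terms of $\|h\|_{L^1}$. The system then bounds $\partial_th$. Since affine maps are solutions, Taylor's formula gives (ii). ∎

### 2.3. The frozen vector field and algebraic inequalities

For $K\in[1,\infty]$ put $[s]=\min\{\max\{s,\sigma\},K\}$ and

$$a_K(t,s):=a(0,t,[s]),\qquad A_K(t,\xi):=a_K(t,|\xi|)\xi,\qquad \bar a:=a_\infty,\qquad\bar A:=A_\infty.$$

Both $a_K$ and $\partial_s(sa_K)$ lie between $L^{-1}[s]^{p-2}$ and $L[s]^{p-2}$. Hence, as for the $p$-Laplacian,

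$$\begin{aligned}\langle A_K(t,\xi)-A_K(t,\zeta),\xi-\zeta\rangle&\ge c^{-1}[\,|\xi|+|\zeta|\,]^{p-2}|\xi-\zeta|^2,\\|A_K(t,\xi)-A_K(t,\zeta)|&\le c\,[\,|\xi|+|\zeta|\,]^{p-2}|\xi-\zeta|.\end{aligned}\tag{2.3}$$

In particular, set $\mathcal E(\xi):=(1+|\xi|)^{p-2}|\xi|^2$ and let $\frac14\le|e|\le\Lambda_1$. Then

$$\begin{aligned}\langle\bar A(t,e+\xi)-\bar A(t,e),\xi\rangle&\ge c^{-1}\mathcal E(\xi),\\|\bar A(t,e+\xi)-\bar A(t,e)|&\le c(1+|\xi|)^{p-2}|\xi|.\end{aligned}\tag{2.4}$$

## 3. Truncation of the solution

This section uses only (A1) and (A2), except for the term $\omega_1$ in (3.7).

### 3.1. An energy estimate

Let $\gamma\ge1$ and $0\le\eta<p-1$, with $\eta>0$ if $\gamma=1$. Put

$$\gamma^*:=\gamma+p-2-\eta+\frac{p\gamma}n.$$

Fix levels $1\le k<k'\le2k$, radii $\frac12\le r'<r\le1$ and times $-1\le t_1<t_1'<t_2\le0$. Set $\mathcal Q=B_r\times(t_1,t_2)$, $\mathcal Q'=B_{r'}\times(t_1',t_2)$, $\Gamma=\frac k{k'-k}+\frac1{r-r'}$ and

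$$X:=\int_{\mathcal Q\cap\{|u|>k\}}\Big(\frac{|u|^\gamma}{t_1'-t_1}+|u|^{\gamma+p-2+\eta(p-1)}+|f||u|^{\gamma-1}\Big)dz.$$

**Lemma 3.1.** *If $f\in L^\gamma(\mathcal Q)$ and $X<\infty$, then, with $c$ depending also on $\gamma$ and $\eta$,*

$$\sup_{t_1'<t<t_2}\int_{B_{r'}\cap\{|u|>k'\}}|u|^\gamma dx+\int_{\mathcal Q'\cap\{|u|>k'\}}|u|^{\gamma-2-\eta}|Du|^pdz\le c\,\Gamma^cX,\tag{3.1}$$

$$\int_{\mathcal Q'\cap\{|u|>k'\}}|u|^{\gamma^*}dz\le c\,\Gamma^cX^{1+p/n}.\tag{3.2}$$

*For $\gamma=1$, the second term in $X$ may be replaced by $|u|^{p-1}+|Du|^{p-1}$.*

*Proof.* Choose a smooth non-decreasing $\zeta$ with $\zeta=0$ on $[0,k]$, $\zeta=1$ on $[\frac{k+k'}2,\infty)$ and $\zeta'\le c\Gamma/k$. Let

$$\psi(s)=\zeta(s)s^{\gamma-1}(2-s^{-\eta}).$$

Let $\phi$ be a standard cut-off function between $\mathcal Q'$ and the parabolic boundary of $\mathcal Q$. We test with $\phi^p\psi(|u|)u/|u|$. If $\gamma>2$, we first replace $s^{\gamma-2}$ by $\min\{s,j\}^{\gamma-2}$ throughout, and let $j\to\infty$ at the end.

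The time term produces $\Psi(|u|)$, where $\Psi(s)=\int_0^s\psi$. We have $\Psi(s)\le cs^\gamma\mathbf 1_{\{s>k\}}$, and $\Psi(s)\ge s^\gamma/(c\Gamma)$ for $s\ge k'$.

The Jacobian of $y\mapsto\psi(|y|)y/|y|$ is symmetric, with eigenvalues $\psi'(s)$ and $\psi(s)/s$ at $s=|y|$. Both lie between $c^{-1}\zeta s^{\gamma-2-\eta}$ and $c\Gamma s^{\gamma-2}\mathbf 1_{\{s>k\}}$. Thus (A1) and (A2) give

$$\Big\langle A(x,t,Du),D\frac{\psi(|u|)u}{|u|}\Big\rangle\ge c^{-1}\zeta|u|^{\gamma-2-\eta}|Du|^p-c\Gamma|u|^{\gamma-2}\mathbf 1_{\{|u|>k\}}.$$

The term containing $D\phi$ is at most $c\Gamma\phi^{p-1}\zeta|u|^{\gamma-1}(1+|Du|^{p-1})$. By Young's inequality, this is at most

$$\varepsilon\phi^p\zeta|u|^{\gamma-2-\eta}|Du|^p+c_\varepsilon\Gamma^p\zeta|u|^{\gamma+p-2+\eta(p-1)}.$$

This proves (3.1). Omitting Young's inequality gives the variant for $\gamma=1$.

For (3.2), apply (3.1) with $\frac{k+k'}2$ in place of $k'$. Then use (2.2) with

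$$w=\tilde\zeta(|u|)\,|u|^{\frac{\gamma+p-2-\eta}p},\qquad s=\frac{p\gamma}{\gamma+p-2-\eta}\geq1,$$

where $\tilde\zeta$ increases from $0$ to $1$ on $[\frac{k+k'}2,k']$. ∎

### 3.2. Boundedness up to a linear error

**Proposition 3.2.** *Let $\|u\|_{q,1}\le S$ and $\mathbf F_m\le1$. There is $M\ge1$, depending only on $n,N,p,L,m,S$, such that*

$$Z:=Q_{1/2}\cap\{|u|>M\},\qquad\Xi:=\big(1+|Du|\mathbf 1_{\{|u|<2M\}}\big)\mathbf 1_Z$$

*satisfy*

$$\int_Z|u|^qdz\le c\,\mathbf F_m^m,\qquad\int_Z\big(|u|^d+\Xi^p\big)dz\le c\,\mathbf F_d^d.\tag{3.3}$$

*Proof.* Take $\eta=0$ if $p\ge2$ and $d=2$, and take $\eta>0$ small otherwise. By (1.4) and $\kappa_m>0$, we can arrange that

$$\max\{m,\ m+p-2+\eta(p-1)\}\le q<m^*.$$

Inequality (3.2) with $\gamma=m$, $k=1$ and $k'=2$ gives $\int_{Q_{7/8}}|u|^{m^*}\le c$. Hence

$$\int_{Q_{7/8}\cap\{|u|>M_0\}}|u|^qdz\le cM_0^{q-m^*}\qquad\text{for every }M_0\ge1.\tag{3.4}$$

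Let $k_j=M_0(2-2^{-j})$, $r_j=\frac34+2^{-j-3}$ and $Y_j=\int_{Q_{r_j}\cap\{|u|>k_j\}}|u|^q$. Since $|f||u|^{m-1}\le|f|^m+|u|^m$, inequality (3.2) yields

$$Y_{j+1}\le C^{j+1}(Y_j+\mathbf F_m^m)^{1+p/n},$$

with $C$ independent of $M_0$. For large $M_0$, (3.4) and Lemma 2.1 give

$$\int_{Q_{3/4}\cap\{|u|>2M_0\}}|u|^qdz\le\mathbf F_m^m.\tag{3.5}$$

Suppose now that $m>d$, so that $p<2$ and $q=m$. We repeat the iteration with $\gamma=d$, levels increasing from $2M_0$ to $4M_0$, radii decreasing from $\frac34$ to $\frac58$, and $Y_j$ defined with $|u|^d$.

If $d^*\ge d$, the recursion is as before, with $\mathbf F_d^d$ in place of $\mathbf F_m^m$. If $d^*<d$, we interpolate $L^d$ between $L^{d^*}$ and $L^m$, using $\int_{Q_1}|u|^m\le c$. This gives

$$Y_{j+1}\le C^{j+1}(Y_j+\mathbf F_d^d)^{\vartheta(1+p/n)},\qquad\vartheta=\frac{m-d}{m-d^*},$$

and

$$\vartheta\Big(1+\frac pn\Big)=\frac{m^*-d^*}{m-d^*}>1.$$

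By (3.4), $Y_0$ is again small for large $M_0$. Therefore $\int_{Q_{5/8}\cap\{|u|>4M_0\}}|u|^d\le\mathbf F_d^d$.

In all cases, the quantity $X$ for $\gamma=d$, $k=4M_0$, $\mathcal Q=Q_{5/8}$ and $\mathcal Q'=Q_{1/2}$ is now at most $c\mathbf F_d^d$. So (3.1) with $k'=M:=8M_0$ completes the proof. ∎

Fix a smooth map $\mathcal T:\mathbb R^N\to\mathbb R^N$ with $\mathcal T(y)=y$ for $|y|\le M$, $\mathcal T(y)=0$ for $|y|\ge2M$, and $|\mathcal T(y)|\le|y|$. Put $U:=\mathcal T(u)$. Then $|U|\le2M$ and, in $Q_{1/2}$, $|u-U|\le2|u|\mathbf 1_Z$. By the chain rule,

$$\partial_tU-\operatorname{div}\bar A(t,DU)=g_1+g_2+\operatorname{div}H\qquad\text{in }Q_{1/2},\tag{3.6}$$

where

$$g_1=D\mathcal T(u)f,\qquad g_2=-\sum_iD^2\mathcal T(u)\big(D_iu,A_i(x,t,Du)\big),$$

$$H=D\mathcal T(u)A(x,t,Du)-\bar A(t,DU).$$

We have $|g_1|\le c|f|$, $|g_2|\le c\,\Xi^p$ and

$$\begin{aligned}|H|&\le\omega_1|DU|^{p-1}+c\sigma^{p-1}\mathbf 1_{\{|DU|<\sigma\}}&&\text{outside }Z,\\|H|+(1+|DU|)^{p-1}&\le c\,\Xi^{p-1}&&\text{in }Z.\end{aligned}\tag{3.7}$$

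The flux $\bar A(t,DU)+H$ is bounded by $c(1+|DU|+\Xi)^{p-1}$, and its product with $DU$ is at least $c^{-1}|DU|^p-c(1+\Xi^p)$. Testing (3.6) with $\phi^pU$ therefore gives

$$\int_{Q_{1/4}}|DU|^pdz\le c.\tag{3.8}$$

### 3.3. The critical integrability

For the Cauchy problem of the fast diffusion equation, data in the critical Lebesgue space lead to immediate boundedness [22, Ch. 6]. The next result is a local and vectorial counterpart.

**Proposition 3.3.** *Let $p\le\frac{2n}{n+2}$, $u\in L^{m_0}(Q_1)$ and $f\in L^{n+2}(Q_1)$. Then $u\in L^\infty(Q_{1/2})$.*

*Proof.* We use Lemma 3.1 with $\gamma=m_0\in[2,n)$ and $\eta=0$, so that $\gamma^*=\gamma$. Constants may depend on $\|f\|_{L^{n+2}}$. For $y_0\le1$, $b>1$ and $k_0\ge2$ to be chosen, put

$$y_j=y_0b^{-j},\qquad\delta_j=y_j^{1/n},\qquad k_j=k_0(2-2^{-j}),\qquad r_j=\tfrac12+\tfrac382^{-j}.$$

Let $T_0=\frac34$ and $T_{j+1}=T_j-3\delta_j$. We claim that

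$$Y_j:=\sup_{-T_j<t<0}\int_{B_{r_j}\cap\{|u|>k_j\}}|u|^\gamma dx\le y_j.$$

Assume this for $j$, and fix $t\in(-T_{j+1},0]$. On the set $(B_{r_j}\times(t-3\delta_j,t))\cap\{|u|>k_j\}$ we have $\int|u|^\gamma\le3\delta_jy_j$. Since $\gamma\le n+2$, Hölder's inequality gives, on the same set,

$$\int|f||u|^{\gamma-1}dz\le c(\delta_jy_j)^{\frac{n+1}{n+2}}=c\,y_j^{1+\frac1{n(n+2)}}.$$

Thus $X\le cy_j$ on this cylinder, with $t_1'=t-2\delta_j$. By (3.2), the integral of $|u|^\gamma$ over $(t-2\delta_j,t)$, at the intermediate radius and level, is at most $C^{j+1}y_j^{1+p/n}$. We insert this into (3.1) with $t_1=t-2\delta_j$ and $t_1'=t-\delta_j$. As $t$ is arbitrary, we get

$$Y_{j+1}\le C^{j+1}\Big(y_j^{1+\frac{p-1}n}+y_j^{1+\frac1{n(n+2)}}\Big)\le C^{j+1}y_j^{1+\beta}$$

for some $\beta>0$, after enlarging $C$. The constant $C$ does not depend on $y_0$, $b$ or $k_0$.

Choose $b=C^{1/\beta}$, and then $y_0$ so small that $Cy_0^\beta\le1/b$ and $3\sum_j\delta_j\le\frac12$. This closes the induction step. Finally, (3.1) gives

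$$Y_0\le c\int_{Q_1\cap\{|u|>k_0/2\}}(|u|^\gamma+|f|^\gamma)\,dz,$$

which is at most $y_0$ for large $k_0$. Hence $|u|\le2k_0$ in $Q_{1/2}$. ∎

## 4. A family of frozen problems

### 4.1. Gradient bounds

For finite $K$, the system

$$\partial_tv=\operatorname{div}A_K(t,Dv)\tag{4.1}$$

is uniformly parabolic, so (L3) applies.

**Lemma 4.1.** *Let $v$ solve (4.1) in a cylinder, with $K<\infty$. Then $Dv$ is locally bounded, up to the final time. Moreover, $w=|Dv|^2$ is a subsolution of $\partial_tw=\operatorname{div}(\mathbb BDw)$, where $\mathbb B$ is symmetric with eigenvalues between $L^{-1}[|Dv|]^{p-2}$ and $L[|Dv|]^{p-2}$.*

*Proof.* Put $\mathbb B_{ij}=a_K\delta_{ij}+|Dv|^{-1}\partial_sa_K\,D_iv\cdot D_jv$. Its eigenvalues lie between $a_K$ and $\partial_s(sa_K)$.

Differentiate (4.1) in $x_j$, test with $D_jv\,\chi(w)\phi^2$, and sum over $j$. Here $\chi\geq0$ is Lipschitz, non-decreasing and eventually constant. With $\mathsf X'=\chi$, we obtain

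$$\frac12\int\Big(\phi^2\partial_t\mathsf X(w)+\mathbb BDw\cdot D(\chi(w)\phi^2)\Big)+\int\Big(a_K|D^2v|^2+\partial_sa_K|Dv|\,|D|Dv||^2\Big)\chi(w)\phi^2=0.$$

The last bracket is at least $L^{-1}[|Dv|]^{p-2}|D^2v|^2$. Take $\chi=\min\{1+w,j\}^\beta$ and let $j\to\infty$. For $W=(1+w)^{(1+\beta)/2}$ this gives

$$\sup_t\int\phi^2W^2dx+\int\phi^2|DW|^2dz\le c_{K,\sigma}(1+\beta)^2\int(|D\phi|^2+|\partial_t\phi|)W^2dz.$$

Moser's iteration shows that $w$ is locally bounded. The choice $\chi=1$ then gives the subsolution property. ∎

**Lemma 4.2.** *If $v$ solves (4.1) in $Q_{1/4}$ with $K<\infty$ and $|v|\le2M$, then $|Dv|\le\Lambda$ in $Q_{1/8}$. The constant $\Lambda$ depends only on $n,N,p,L,M$.*

*Proof.* For $\lambda\ge2$ and a small $\varepsilon$, put $\rho=M/(\varepsilon\lambda)$ and $\mu=[\lambda]^{p-2}$. Suppose that $|Dv|\le2\lambda$ on a cylinder $B_\rho(x)\times(t-\rho^2/\mu,t)\subset Q_{1/4}$. We claim that $|Dv|\le\lambda$ on $B_{\rho/2}(x)\times(t-\rho^2/(4\mu),t)$.

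Rescale the cylinder to $Q_1$ and divide $v$ by $\lambda\rho$. Then $|v|\le2\varepsilon$, $|Dv|\le2$, and the flux is bounded by $c$. The ellipticity is comparable to $1$ on $\{|Dv|\ge\frac12\}$. Testing with $\phi^2v$ gives $|Q_{3/4}\cap\{|Dv|>\frac12\}|\le c\varepsilon$. By Lemma 4.1, $(|Dv|^2-\frac14)_+$ is a subsolution of a uniformly parabolic equation. By (L1) it is at most $c\varepsilon^{1/2}$ in $Q_{1/2}$. This proves the claim for a suitable $\varepsilon$.

Now let $\lambda_j=2^j\Lambda$, with corresponding $\rho_j$ and $\mu_j$. Starting from $\mathcal Q_0=Q_{1/8}$, obtain $\mathcal Q_{j+1}$ from $\mathcal Q_j$ by adding $\rho_j$ to the radius and $\rho_j^2/\mu_j$ to the depth. Since $\rho_j\le c\lambda_j^{-1}$ and $\rho_j^2/\mu_j\le c\lambda_j^{-\min\{2,p\}}$, all these cylinders lie in $Q_{3/16}$ if $\Lambda$ is large.

By Lemma 4.1, $|Dv|\le\lambda_j$ on $\mathcal Q_j$ for large $j$. The claim carries this bound from $j+1$ to $j$, and hence down to $j=0$. ∎

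### 4.2. The comparison estimate

**Lemma 4.3.** *Under the assumptions of Proposition 3.2, let $\omega_1\le1$ and $\varepsilon>0$. There is $v$ on $Q_{1/4}$ with $|v|\le2M$ such that*

$$\partial_tv=\operatorname{div}\bar A(t,Dv)\quad\text{and}\quad|Dv|\le\Lambda\qquad\text{in }Q_{1/8},\tag{4.2}$$

*and*

$$\int_{Q_{1/4}}|U-v|^2dz\le c\Big(\mathbf F_d^d+\omega_1^2+(\omega_1+\sigma^{p-1})\big|Q_{1/4}\cap\{|DU|<\tfrac18\}\big|\Big)+\varepsilon.\tag{4.3}$$

*Proof.* Mollify (3.6) in space and time, with a kernel that uses only past times. On $Q_{1/4}$, the smooth map $U_\delta$ solves (3.6) with the mollified data $g_{1,\delta}$, $g_{2,\delta}$ and with

$$H^\delta=(\bar A(t,DU)+H)_\delta-\bar A(t,DU_\delta).$$

The function $H^\delta$ is bounded, and $H^\delta\to H$ in $L^{p'}$ as $\delta\to0$.

Choose $K\ge\max\{\Lambda,\|DU_\delta\|_\infty\}$, to be enlarged below. Let $v$ solve (4.1) in $Q_{1/4}$ with $v=U_\delta$ on the parabolic boundary. Testing with $(|v|-2M)_+v/|v|$ shows that $|v|\le2M$. So Lemma 4.2 gives (4.2).

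Put $b=1+|DU_\delta|$, $h=|H^\delta|$, $y=|DU_\delta-Dv|$ and

$$\mathcal M=\langle A_K(t,DU_\delta)-A_K(t,Dv),DU_\delta-Dv\rangle\ge0.$$

We claim that, for large $K$,

$$hy-\mathcal M\le c\,(b^{p-1}+h)^{p'-2}h^2+h\mathbf 1_{\{|DU_\delta|<1/16\}}.\tag{4.4}$$

This is clear if $|DU_\delta|<\frac1{16}$ and $y<1$. Otherwise (2.3) gives $\mathcal M\ge c_2^{-1}\min\{b+y,K\}^{p-2}y^2$.

Define $y_0$ by $(b+y_0)^{p-2}y_0=c_2h$. Then $y_0\le c(b^{p-1}+h)^{p'-2}h$, and we may assume $K\ge\sup(b+y_0)$. The function $y\mapsto\min\{b+y,K\}^{p-2}y$ is increasing, so $hy\le\mathcal M$ for $y\ge y_0$. For $y<y_0$ we have $hy\le hy_0$. This proves (4.4).

Now test the difference of the two systems with $U_\delta-v$, which is bounded by $4M$.

- The term with $g_{2,\delta}$ contributes at most $c\int\Xi^p\le c\mathbf F_d^d$.
- If $d=1$, the term with $g_{1,\delta}$ contributes at most $c\mathbf F_1$.
- If $d=2$, it contributes at most $c\mathbf F_2^2+\frac14\sup_t\int|U_\delta-v|^2dx$.

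Using (4.4) and choosing $\delta$ small, we obtain

$$\int_{Q_{1/4}}|U-v|^2\le c\mathbf F_d^d+c\int_{Q_{1/4}}\Big(\big((1+|DU|)^{p-1}+|H|\big)^{p'-2}|H|^2+|H|\mathbf 1_{\{|DU|<1/8\}}\Big)+\varepsilon.$$

By (3.7), the integrand is at most $c\,\Xi^p$ in $Z$. Outside $Z$ it is at most

$$c\,\omega_1^2(1+|DU|)^p+c(\omega_1+\sigma^{p-1})\mathbf 1_{\{|DU|<1/8\}}.$$

Estimates (3.3) and (3.8) now give (4.3). ∎

### 4.3. Affine approximation of frozen solutions

**Lemma 4.4.** *Given $\Lambda\geq1$, there is $\Lambda_0\geq1$ with the following property. For every $\tau\in(0,1)$ there are $\sigma_0,\rho_0>0$ such that, if $\sigma\le\sigma_0$ and $v$ satisfies (4.2), then*

$$\|v-\ell\|_{q,\rho}\le\tau$$

*for some $\rho\in[\rho_0,\frac1{16}]$ and some affine $\ell$ with $|D\ell|\le\Lambda_0$.*

*Proof.* Let $\mathfrak m(\rho)=\operatorname{ess\,sup}_{Q_\rho}|Dv|$. Testing the system with a function of $x$ alone controls the time variation of the spatial means of $v$. Hence

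$$\operatorname{osc}_{Q_\rho}v\le c\rho\big(\mathfrak m(\rho)+\max\{\mathfrak m(\rho),\sigma\}^{p-1}\big).\tag{4.5}$$

If $\|v-\ell\|_{2,\rho}\le1$, then (4.5) implies $|D\ell|\le c$ and $|v-\ell|\le c\rho$ in $Q_\rho$. By interpolation it therefore suffices to prove the lemma with $2$ in place of $q$.

Choose $\delta\in(0,1)$ such that $c(\delta+\delta^{p-1})\le\tau$, with $c$ as in (4.5), and let $\sigma_0=\delta$. For $\vartheta\le\frac14$ and $J\in\mathbb N$, one of the radii $\rho=\vartheta^j/16$, $0\le j<J$, satisfies

$$\mathfrak m(\rho)^2-\mathfrak m(\vartheta\rho)^2\le\Lambda^2/J.$$

If $\mathfrak m(\vartheta\rho)\le\delta$, then (4.5) gives the conclusion at radius $\vartheta\rho$, with a constant $\ell$.

Otherwise write $\mathfrak m=\mathfrak m(\rho)$ and $W=\mathfrak m^2-\max\{|Dv|^2,\delta^2/4\}$. By Lemma 4.1 with $K=\Lambda$, $W$ is a non-negative supersolution in $Q_\rho$, with ellipticity depending on $\delta$. Its infimum over $Q_{\vartheta\rho}$ is at most $\Lambda^2/J$. We apply the weak Harnack inequality in (L1), and bound $W$ by $\Lambda^2$ for $t>-2\vartheta^2\rho^2$. This gives

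$$⨍_{Q_{\rho/2}}W\,dz\le\frac{c_{\delta,\vartheta}}J+c\vartheta^2.\tag{4.6}$$

Next, $\partial_tv-\bar a(t,\mathfrak m)\Delta v=\operatorname{div}G$, where

$$G=\big(\bar a(t,|Dv|)-\bar a(t,\mathfrak m)\big)Dv,\qquad|G|\le c_\delta W.$$

Let $h$ solve $\partial_th=\bar a(t,\mathfrak m)\Delta h$ in $Q_{\rho/2}$ with the boundary values of $v$. The energy estimate gives $\|v-h\|^2_{2,\rho/2}\le c_\delta⨍_{Q_{\rho/2}} W$. By Lemma 2.2(ii) and (4.5), for $\theta\le\frac12$,

$$\inf_\ell\|v-\ell\|_{2,\theta\rho/2}\le c_\delta\theta+c_{\delta,\theta}\Big(⨍_{Q_{\rho/2}}W\,dz\Big)^{1/2}.$$

By (4.6), the right-hand side is less than $\tau$ if we choose $\theta$, then $\vartheta$, and then $J$ suitably. ∎

The next lemma replaces linearization when $\partial_sa$ has no modulus of continuity.

**Lemma 4.5.** *Let $v$ satisfy (4.2), and let $\ell$ be affine with $\frac14\le|D\ell|\le\Lambda_1$ and $E:=\|v-\ell\|_{2,1/8}\le1$. There is $\alpha\in(0,1)$, with the same dependencies as $c$, such that for $\theta\le\frac1{32}$*

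$$\inf_{\ell'}\|v-\ell'\|_{2,\theta}\le c\theta^\alpha E+c_\theta E^{1+\alpha}.$$

*Proof.* Put $e=D\ell$, $\hat e=e/|e|$, $\mathsf a(t)=\bar a(t,|e|)$ and $w=v-\ell$. For $|y|\le\frac18$ define

$$\beta(t,y)=(|e|+y)\,\bar a(t,|e|+y)-|e|\,\mathsf a(t),$$

and extend $\beta(t,\cdot)$ to $\mathbb R$ with slope one. Then $c^{-1}\le\partial_y\beta\le c$. So the field

$$\mathcal S(t,\xi)=\mathsf a(t)\big(\xi-\langle\hat e,\xi\rangle\hat e\big)+\beta(t,\langle\hat e,\xi\rangle)\,\hat e$$

is Lipschitz and strongly monotone.

We have $|e+\xi|=|e|+\langle\hat e,\xi\rangle+O(|\xi|^2)$, and $\bar a$ is Lipschitz near $|e|$. Hence, for bounded $\xi$,

$$|\bar A(t,e+\xi)-\bar A(t,e)-\mathcal S(t,\xi)|\le c|\xi|^2.$$

Thus $\partial_tw-\operatorname{div}\mathcal S(t,Dw)=\operatorname{div}G$ with $|G|\le c|Dw|^2$. Since $Dw$ is bounded, (2.4) and (L2) give

$$\|Dw\|_{L^{2+2\alpha}(Q_{1/16})}\le cE,\qquad\|G\|_{L^2(Q_{1/16})}\le cE^{1+\alpha}.$$

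Let $h$ solve $\partial_th=\operatorname{div}\mathcal S(t,Dh)$ in $Q_{1/16}$ with the boundary values of $w$. Then

$$\|w-h\|_{L^2}\le cE^{1+\alpha},\qquad\|h\|_{L^2}+\|Dh\|_{L^2}\le cE.$$

With $y=\langle\hat e,Dh\rangle$, the system for $h$ reads

$$\partial_th-\mathsf a\Delta h=\operatorname{div}\big((\beta(t,y)-\mathsf ay)\hat e\big).\tag{4.7}$$

Apply $\langle\hat e,D\,\cdot\rangle$ to (4.7), and let $B=\hat e^T\hat e$, an $n\times n$ matrix with $0\le B\le I$. We find the *scalar* uniformly parabolic equation

$$\partial_ty=\operatorname{div}\big((\mathsf a(I-B)+\partial_y\beta\,B)Dy\big).$$

After decreasing $\alpha$, (L1) gives $\operatorname{osc}_{Q_\rho}y\le c\rho^\alpha E$ for $\rho\le\frac1{32}$. So, up to a function of $t$ alone, the field on the right of (4.7) is bounded by $c\rho^\alpha E$ in $Q_\rho$.

Compare $h$ in $Q_\rho$ with the solution of $\partial_t\tilde h=\mathsf a\Delta\tilde h$ having the same boundary values. By Lemma 2.2(ii), the quantity $\mathcal X(\rho)=\inf_{\ell'}\|h-\ell'\|_{2,\rho}$ satisfies

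$$\mathcal X(\vartheta\rho)\le c\vartheta\mathcal X(\rho)+c_\vartheta\rho^\alpha E.$$

Fixing $\vartheta$ with $c\vartheta\le\vartheta^\alpha/2$ and iterating gives $\mathcal X(\theta)\le c\theta^\alpha E$. The lemma follows. ∎

## 5. The pointwise estimate

### 5.1. Step 1: reaching a flat scale

**Proposition 5.1.** *Given $S\ge1$, there is $\Lambda_0\ge1$ with the following property. For every $\tau\in(0,1)$ there is $\varepsilon>0$ such that, if*

$$\inf_{\mathsf k}\|u-\mathsf k\|_{q,1}\le S\qquad\text{and}\qquad\mathbf F_m+\omega_1+\sigma\le\varepsilon,$$

*then $\|u-\ell\|_{q,\rho}\le\tau$ for some $\rho\in(0,\frac12]$ and some affine $\ell$ with $|D\ell|\le\Lambda_0$.*

*Proof.* Subtract the optimal constant from $u$. Take $v$ from Lemma 4.3, and take $\rho\ge\rho_0$ and $\ell$ from Lemma 4.4 with $\tau/2$. By (3.3), (4.3) and $|U|,|v|\le2M$, the norm $\|u-v\|_{L^q(Q_{1/4})}$ is as small as we wish when $\varepsilon$ is small. Since $\rho_0$ does not depend on $\varepsilon$, we can ensure that $\|u-v\|_{q,\rho}\le\tau/2$. ∎

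### 5.2. Step 2: improvement of flatness

**Proposition 5.2.** *Assume (A4) if $d=1$. Given $\Lambda_1\ge1$, there are $\theta\in(0,\frac1{32}]$, $\tau_0\in(0,1)$ and $c_1\geq 1$ with the following property. Let $\ell$ be affine, put $E=\|u-\ell\|_{d,1}$, and suppose that*

$$\tfrac14\le|D\ell|\le\Lambda_1,\qquad\|u-\ell\|_{q,1}\le1,\qquad\max\{E,\mathbf F_m,\omega_1,\sigma\}\le\tau_0.$$

*Then there is an affine $\ell'$ with $\|u-\ell'\|_{q,\theta}\le1$ and*

$$\|u-\ell'\|_{d,\theta}\le\tfrac12E+c_1(\mathbf F_d+\omega_1),\qquad|D\ell'-D\ell|\le c_1(E+\mathbf F_d+\omega_1).\tag{5.1}$$

*Proof.* We may assume that $\ell(0)=0$, so that Proposition 3.2 applies with $S=\Lambda_1+1$. Put

$$e=D\ell,\qquad w=U-\ell,\qquad\mathcal D=E+\mathbf F_d+\omega_1\le3\tau_0.$$

We may assume $\mathcal D>0$. We have $|w|\le c$ and, by (3.3), $\|w\|_{L^d(Q_{1/2})}\le c\mathcal D$.

*A Caccioppoli inequality.* Test (3.6) with $\phi^Pw$, where $P=\max\{2,p\}$, and use (2.4). Since $w$ is bounded,

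$$(1+|Dw|)^{p-2}|Dw||w|\phi^{P-1}\le\varepsilon\,\mathcal E(Dw)\phi^P+c_\varepsilon|w|^2.$$

To see this, distinguish whether $|w|\le\varepsilon\phi|Dw|$ or not.

By (3.3), the terms with $g_1$ and $g_2$, and the terms with $H$ on $Z$, contribute at most $c\mathbf F_d^d+c\int|w|^2$. Where $|DU|<\sigma$ we have $|Dw|\ge\frac18$. So outside $Z$, (3.7) gives

$$|H|\le c\,\omega_1+c(\omega_1+\sigma^{p-1})(1+|Dw|)^{p-2}|Dw|.$$

Moreover, $\omega_1|Dw|\le(\varepsilon+c\omega_1)\mathcal E(Dw)+c_\varepsilon\omega_1^2$. For small $\tau_0$ we can absorb the energy terms, and we obtain

$$\int_{Q_{\rho/2}}\mathcal E(Dw)\,dz\le c\int_{Q_\rho}|w|^2dz+c(\mathbf F_d^d+\omega_1^2),\qquad\rho\in\{\tfrac12,\tfrac18\}.\tag{5.2}$$

*The case $d=1$.* Let $\mathcal A(t)=D_\xi\bar A(t,e)$, which has the form required in Lemma 2.2. We have

$$|\bar A(t,e+\xi)-\bar A(t,e)-\mathcal A(t)\xi|\le c\,\mathcal E(\xi).$$

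This follows from (A4) for $|\xi|\le\frac18$, and from (2.4) for $|\xi|>\frac18$. Consequently

$$\partial_tw-\operatorname{div}(\mathcal ADw)=g_1+g_2+\operatorname{div}G,\qquad|G|\le c\big(\mathcal E(Dw)+\omega_1+\Xi^p\big).$$

By Lemma 2.2(i), on each $Q_\rho\subset Q_{1/2}$ we can write $w=h+\mathsf z$, where $h$ solves the homogeneous linear system and

$$\|\mathsf z\|_{L^\nu(Q_\rho)}\le c\Big(\mathbf F_1+\omega_1+\int_{Q_\rho}\mathcal E(Dw)\,dz\Big).\tag{5.3}$$

We use this decomposition twice. Since $|w|^2\le c|w|$, (5.2) gives $\int_{Q_{1/4}}\mathcal E(Dw)\le c\mathcal D$. Then (5.3) with $\rho=\frac14$ and Lemma 2.2(ii) yield $\|w\|_{L^\nu(Q_{1/8})}\le c\mathcal D$.

Since also $|w|^2\le c|w|^\nu$, (5.2) now improves to

$$\int_{Q_{1/16}}\mathcal E(Dw)\,dz\le c(\mathcal D^\nu+\mathbf F_1+\omega_1).$$

Decompose again with $\rho=\frac1{16}$. Then $\|h\|_{L^1}\le c\mathcal D$, and Lemma 2.2(ii), (5.3) and (3.3) give

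$$\inf_{\ell'}\|u-\ell'\|_{1,\theta}\le c\theta\mathcal D+c_\theta(\mathcal D^\nu+\mathbf F_1+\omega_1).\tag{5.4}$$

*The case $d=2$.* Where $|DU|<\frac18$ we have $|Dw|\geq\frac18$. So (5.2) gives $|Q_{1/4}\cap\{|DU|<\frac18\}|\le c\mathcal D^2$. Lemma 4.3 with $\varepsilon=\mathcal D^4$ provides $v$ satisfying (4.2) and

$$\|U-v\|_{L^2(Q_{1/4})}\le c(\mathbf F_2+\omega_1)+c(\omega_1+\sigma^{p-1})^{1/2}\mathcal D+\mathcal D^2.$$

In particular, $\|v-\ell\|_{2,1/8}\le c\mathcal D\le1$ for small $\tau_0$. Lemma 4.5 and (3.3) give

$$\inf_{\ell'}\|u-\ell'\|_{2,\theta}\le c\theta^\alpha\mathcal D+c_\theta\big(\mathcal D^\alpha+(\omega_1+\sigma^{p-1})^{1/2}\big)\mathcal D+c_\theta(\mathbf F_2+\omega_1).\tag{5.5}$$

*Conclusion.* In (5.4) or (5.5), choose first $\theta$ and then $\tau_0$ small, and let $\ell'$ be a minimizer. This proves the first inequality in (5.1).

The triangle inequality gives $\|\ell'-\ell\|_{d,\theta}\le c_\theta\mathcal D$, which implies the second. It also shows that $|U-\ell'|\le c_\theta$ in $Q_\theta$. Since $q\ge d$, (3.3) then gives

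$$\|u-\ell'\|_{q,\theta}\le c_\theta\big(\mathbf F_m^{m/q}+\mathcal D^{d/q}\big).$$

This is at most $1$ after a last reduction of $\tau_0$. ∎

### 5.3. Step 3: the iteration

*Proof of Theorem 1.2.* By (2.1) we may assume $z_0=0$ and $\lambda=r=1$. Then $\inf_{\mathsf k}\|u-\mathsf k\|_{q,1/2}\le2S$. For any prescribed $\varepsilon>0$, a suitable choice of $c$ and $R_0$ ensures that

$$\sigma+\sup_{\rho\le1/2}\big(\mathbf F_m(\rho)+\omega(\rho)\big)+\int_0^1\big(\mathbf F_d(\rho)+\omega(\rho)\big)\frac{d\rho}\rho\le\varepsilon.$$

Take $\Lambda_0$ from Proposition 5.1 with $2S$. Take $\theta,\tau_0,c_1$ from Proposition 5.2 with $\Lambda_1=\Lambda_0+1$. Set $\tau=\min\{\tau_0,1/(16c_1)\}$, and let $\varepsilon$ be small in terms of these quantities. By (2.1) with $\lambda=1$, both propositions apply at every radius $\rho\le\frac12$.

Apply Proposition 5.1 at radius $\frac12$. It gives $\rho\le\frac14$ and $\ell$ with $|D\ell|\le\Lambda_0$ and $\|u-\ell\|_{q,\rho}\le\tau$. If $|D\ell|\le\frac12$, then $\|u-\ell(0)\|_{q,\rho}\le1$, and we apply Proposition 5.1 again at radius $\rho$. Either this continues indefinitely, or we reach $\rho$ and $\ell_0$ with

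$$\tfrac12<|D\ell_0|\le\Lambda_0,\qquad\|u-\ell_0\|_{q,\rho}\le\tau.$$

In the second case, apply Proposition 5.2 successively at the radii $\rho_j=\theta^j\rho$. Put

$$E_j=\|u-\ell_j\|_{d,\rho_j},\qquad\delta_j=\mathbf F_d(\rho_j)+\omega(\rho_j).$$

Comparison with the integral above gives $\sum_j\delta_j\le c\varepsilon$. As long as the proposition applies, $E_{j+1}\le\frac12E_j+c_1\delta_j$. For small $\varepsilon$, this implies $E_j\le\tau$ and $\sum_jE_j\le2\tau+c\varepsilon$. Hence

$$\sum_j|D\ell_{j+1}-D\ell_j|\le2c_1\tau+c\varepsilon\le\tfrac14.$$

The slopes therefore remain in $[\frac14,\Lambda_1]$ in norm, and by induction the proposition applies for every $j$.

In both cases we have radii $\rho_j\to0$ and affine maps $\ell_j$ with $|D\ell_j|\le\Lambda_1$ and $\|u-\ell_j\|_{1,\rho_j}\le1$. Let $\phi\in C_0^\infty(Q_1)$ have integral one, and let $\phi_j$ be its normalized parabolic rescaling to $Q_{\rho_j}$. Integration by parts gives $|\int\phi_jDu\,dz|\le\Lambda_1+c$. Since the origin is a Lebesgue point, $|Du(0)|\le\Lambda_1+c$. ∎

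## 6. Proof of Theorem 1.1 and Corollary 1.3

We first derive (1.5) from integral bounds on the gradient.

**Lemma 6.1.** *In the normalized setting, let $m=d$ and $\mathbf F_d\le1$. Assume one of the following:*

- *$d=2$, $p>\frac{2n}{n+2}$ and $⨍_{Q_1}|Du|^p\le1$;*
- *$d=1$, $p\ge2$ and $⨍_{Q_1}|Du|^{p-1}\le1$.*

*Then $\inf_{\mathsf k}\|u-\mathsf k\|_{q,1/2}\le c$.*

*Proof.* By the system, a smoothly weighted spatial mean of $u$ varies in time by at most $c\int_{Q_1}(1+|Du|^{p-1}+|f|)\le c$. After subtracting a constant, Poincaré's inequality gives $\int_{Q_1}|u|^p\le c$ in the first case, and $\int_{Q_1}|u|^{p-1}\le c$ in the second.

In the second case, we conclude by (3.2) and the last sentence of Lemma 3.1, with $\gamma=1$ and $\eta$ small. In the first case we are done if $p\ge2$.

For $p<2$, put $Y(r)=\int_{Q_r}|u|^2$. Since $p(n+2)/n>2$, Hölder's inequality, (2.2) and (3.1) with $\gamma=2$, $\eta=0$ give, for $\frac12\le r'<r\le1$,

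$$Y(r')\le c\Big(\sup_t\int_{B_{r'}}|u|^2dx\Big)^{\frac2{n+2}}\le c\Big(\frac{1+Y(r)}{(r-r')^c}\Big)^{\frac2{n+2}}\le\frac12Y(r)+\frac c{(r-r')^c}.$$

The standard absorption lemma [12, Lemma 6.1] yields $Y(\frac12)\le c$. ∎

In the next two proofs we take $\lambda\ge1$ and $r=R\min\{1,\lambda^{(p-2)/2}\}$. Then $Q_r^\lambda(z)\subset Q_R(z)$, and

$$\frac{|Q_R|}{|Q^\lambda_r|}=\begin{cases}\lambda^{p-2}&\text{if }p\ge2,\\\lambda^{n(2-p)/2}&\text{if }p<2.\end{cases}\tag{6.1}$$

*Proof of Theorem 1.1.* We use Theorem 1.2 with $d=2$. In case (a) we take $m=2$.

In case (b), $u\in L^{m_0}_{loc}$; for $p=\frac{2n}{n+2}$ this is automatic, because $m_0=2$. By Proposition 3.3 and scaling, $u$ is locally bounded. So any $m\in(m_0,n+2)$ is admissible.

Let $z\in Q_R(z_0)$ be a Lebesgue point of $Du$, and let $\lambda$ be a large multiple of $\sigma+\|f\|_{L^{n+2,1}(Q_{2R})}^{\frac{n+2}{p(n+1)-n}}+\mathbf U$. Let $f^*$ be the rearrangement of $|f|\mathbf 1_{Q_{2R}}$. For $\rho\le r$, put $\varsigma=|Q_\rho^\lambda|=c\lambda^{2-p}\rho^{n+2}$. The embedding $L^{m,1}\subset L^m$ gives

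$$\mathbf F^\lambda_2(\rho)\le\mathbf F^\lambda_m(\rho)\le c\,\lambda^{\frac{p-2}{n+2}}\,\varsigma^{\frac1{n+2}-\frac1m}\int_0^\varsigma y^{\frac1m}f^*(y)\frac{dy}y.$$

Since $m<n+2$, Fubini's theorem yields

$$\int_0^r\mathbf F^\lambda_2(\rho)\frac{d\rho}\rho+\sup_{\rho\le r}\mathbf F^\lambda_m(\rho)\le c\,\lambda^{\frac{p-2}{n+2}}\|f\|_{L^{n+2,1}(Q_{2R})}.$$

Now $p-1-\frac{p-2}{n+2}=\frac{p(n+1)-n}{n+2}>0$, so (1.6) holds by the choice of $\lambda$.

In case (a), (6.1) gives

$$⨍_{Q^\lambda_r(z)}|Du|^p\le c\lambda^{p-\kappa}⨍_{Q_{2R}}|Du|^p\le\lambda^p.$$

Lemma 6.1, after the scaling (2.1), then gives (1.5) with $S=S(n,N,p,L)$.

In case (b), (6.1) gives

$$⨍_{Q^\lambda_{r/2}(z)}\frac{|u-\mathsf k|^m}{r^m}\le c\,\lambda^{m-\kappa_m/2}⨍_{Q_{2R}}\frac{|u-\mathsf k|^m}{R^m}.\tag{6.2}$$

For the optimal $\mathsf k$, the right-hand side is at most $\lambda^m$, which is (1.5).

In both cases $|Du(z)|\le c\lambda$, and this proves (1.3). ∎

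*Proof of Corollary 1.3.* We use Theorem 1.2 with $d=m=1$, which is allowed because $\kappa_1=p(n+1)-2n>0$. If $p\ge2$, then $Q_\rho^\lambda\subset Q_\rho$. If $p<2$, then $Q^\lambda_\rho\subset Q_{\lambda^{(2-p)/2}\rho}$. Therefore

$$\sup_{\rho\le r}\mathbf F_1^\lambda(\rho)+\int_0^r\mathbf F_1^\lambda(\rho)\frac{d\rho}\rho\le c\int_0^{2r}\mathbf F_1^\lambda(\rho)\frac{d\rho}\rho\le c\,\lambda^{p-1-\min\{1,\kappa_1/2\}}\,\mathbf I_1^{|f|}(z_0,2R).$$

Let $\lambda$ be a large multiple of the right-hand side of the asserted estimate, taken with $c=1$. Then (1.6) holds. Condition (1.5) follows from (6.1) and Lemma 6.1 if $p\ge2$, and as in (6.2) with $m=1$ if $p<2$. ∎

## 7. Proof of Theorem 1.4

**(a)** Let $\varrho=(|x|^4+t^2)^{1/4}$, so that $|\{\varrho<r\}|=c_nr^{n+2}$. Put

$$k(r)=\min\{\psi(c_nr^{n+2}),1/r\}.$$

This function is non-increasing, and a dyadic decomposition shows that $\int_0^1k\,dr=\infty$.

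Let $\tilde k(r)=\int_1^2k(sr)\chi(s)\,ds$, where $0\le\chi\in C_0^\infty(1,2)$ has integral one. Then $\tilde k$ is smooth, $\tilde k\le k$, $r|\tilde k'|\le ck$ and $\int_0^1\tilde k\,dr=\infty$. With $\beta=\min\{1,\frac1{p-1}\}$ and $0<\varepsilon\le\frac12$, define on $\{\varrho<1\}$

$$I(r)=4^{1/\beta}+\varepsilon\int_r^1\tilde k\,ds,\qquad g=I^\beta,\qquad u=x_1\,g(\varrho).$$

The function $g$ tends to infinity at $0$, at most logarithmically. So $u$ is continuous and $Du$ lies in every $L^s$ with $s<\infty$. From $r|g'|\le g/2$ we get $2\le g/2\le|Du|\le2g$. Hence $Du$ is unbounded near the origin. Moreover,

$$|\partial_tu|+|D^2u|\le c(|g'|+\varrho|g''|)\le c\varepsilon I^{\beta-1}k(\varrho).$$

Therefore $f:=\partial_tu-\operatorname{div}A(Du)$ satisfies

$$|f|\le c\varepsilon\big(1+I^{\beta(p-2)}\big)I^{\beta-1}k(\varrho)\le c\varepsilon\,k(\varrho).$$

For small $\varepsilon$ this gives $f^*\le\psi$ a.e. Up to a translation in time, $u$ is the required solution on a small cylinder around the origin.

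The consequences stated after the theorem follow by taking, near $y=0$,

$$\psi(y)=y^{-\frac1{n+2}}\Big(\log\frac1y\,\log\log\frac1y\Big)^{-1}.$$

**(b)** Let $k=\frac p{2-p}$. The function

$$u=\big[(2-p)k^{p-1}(n-k)(T-t)\big]^{\frac1{2-p}}|x|^{-k}$$

is a weak solution of the homogeneous $p$-Laplace equation for $p<\frac{2n}{n+2}$; see [3, §1.2]. It belongs to $L^{m_0,\infty}_{loc}$ because $km_0=n$, and its gradient is unbounded.

**(c)** Keep $k=\frac p{2-p}$, and note that $k\le n$. Let $V_0=(1-|x|^l)_+^l$ with $(l-1)(p-1)\ge1$, so that $\Delta_pV_0$ is bounded.

For $t\ge0$, let $V$ be the $L^2(\mathbb R^n)$ gradient flow of $\frac1p\int|DV|^p$ starting from $V_0$. For $t<0$, put $V=(1+t)_+V_0$. Then $0\le V\le1$ and $\partial_tV-\Delta_pV=g$, where $g$ is bounded and supported in $\overline{B_1}\times[-1,0]$.

For small $t>0$, $V(\cdot,t)$ is a non-zero element of $L^2(\mathbb R^n)$. So $DV$ has a Lebesgue point $(x_1,t_1)$ with $t_1>0$ and $DV(x_1,t_1)\ne0$.

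For $\varsigma\in(0,1)$ and $r=\varsigma^{k+1}$, set

$$u(x,t)=r\varsigma^{-k}\,V\Big(\frac x{r\varsigma},\frac t{r^2}\Big),\qquad z_0=(r\varsigma x_1,r^2t_1).$$

Since $(k+1)(p-1)+1=k$, we have $\partial_tu-\Delta_pu=f$ with $\|f\|_{L^1}=r^{n+1}\varsigma^{n-k}\|g\|_{L^1}$. Moreover, $f$ vanishes in $Q_\rho(z_0)$ for $\rho\le r\sqrt{t_1}$. Consequently, for every $R$,

$$\|u\|_{L^\infty}\le\varsigma,\qquad\mathbf I_1^{|f|}(z_0,R)\le c\,\varsigma^{n-k},\qquad|Du(z_0)|=\varsigma^{-k-1}|DV(x_1,t_1)|.$$

As $\varsigma\to0$, the first two quantities stay bounded and the third diverges. ∎

For $p<\frac{2n}{n+1}$ the potential in (c) even tends to zero. The same example therefore shows that, in this range and for $d=1$, the supremum in (1.6) cannot be omitted.
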